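\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\newtheorem{nota}[prop]{Notations}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cJ}{\mathcal J}
\newcommand{\ex}{\mathbf e}
\newcommand{\eps}{\epsilon}
\newcommand{\md}{\,\mathrm d}
\newcommand{\fp}{\mathrm{f.p.}\!}
\newcommand{\Lpar}{\Lambda_{\mathrm{par}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}
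\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{A parametrix for waves near diffractive points of any order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a parametrix for the Dirichlet problem for the wave equation outside an arbitrary smooth bounded convex obstacle, in any dimension. Rays may graze the boundary to any finite or infinite order, and the boundary may contain segments. The Airy functions of the Melrose--Taylor parametrix, which requires positive curvature, are replaced by the Laplace transform of the area under a Brownian excursion, weighted by the curvature of a boundary geodesic. The error is a smoothing operator. We deduce approximations of diffracted linear pulses and wavetrains to all orders in $C^\infty$, and the complete high frequency expansion of the boundary flux at a grazing point of any finite order.
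\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns linear waves diffracted by a convex obstacle whose boundary may be flat to any order. Wang and Williams \cite{WW25,WW26b} have described wavetrains and pulses that graze such an obstacle, with an error that tends to zero in $H^1$. In \cite[\S1.2]{WW26b} they state two problems that are open, even for linear equations, once the order of grazing exceeds one: to construct a parametrix, and to construct highly regular wavetrain and pulse solutions. We solve both for the linear wave equation outside a convex obstacle.

\subsection{Main results for the exterior of a convex obstacle}
Let $\cO\subset\RR^n$, $n\ge2$, be a bounded convex open set with $C^\infty$ boundary $Y$. Put $m=n-1$ and $\Omega=\RR^n\setminus\overline\cO$. Let $\nu$ be the unit normal pointing into $\Omega$, and let $L=\mathrm d\nu\ge0$ be the shape operator. We study
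\begin{equation}\label{wave}
(\partial_t^2-\Delta)u=0\ \text{ in }\RR\times\Omega,\qquad u=g\ \text{ on }\RR\times Y,\qquad u=0\ \text{ for }t\ll0 .
\end{equation}
The wave scattered from an incoming wave $u_{\mathrm i}$ corresponds to $g=-u_{\mathrm i}$.

For $\lambda>0$ or $\im\lambda>0$, let $\Lambda(\lambda)f$ be the normal derivative on $Y$ of the outgoing solution of $(\Delta+\lambda^2)u=0$, $u|_Y=f$. Let $E_\lambda$ be the outgoing fundamental solution of $-\Delta-\lambda^2$, and put $\hat g=\int e^{i\lambda t}g\md t$. By Green's formula the solution of \eqref{wave} is
\begin{equation}\label{kirch}
u(t,x)=\frac1{2\pi}\int_{\im\lambda=1}e^{-i\lambda t}\int_Y\Big(\partial_{\nu(y)}E_\lambda(x-y)\,\hat g-E_\lambda(x-y)\,\Lambda(\lambda)\hat g\Big)\md y\md\lambda .
\end{equation}
Everything here is explicit except $\Lambda$. Since $\Lambda(-\bar\lambda)f=\overline{\Lambda(\lambda)\bar f}$, it suffices to describe $\Lambda(\lambda)$ for $\lambda$ in
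\[
\cQ\coloneqq[1,\infty)\cup\big(i+[0,\infty)\big).
\]

Let $d=d(y,y')$ be the geodesic distance on $Y$, and set
\[
\cU\coloneqq\{(y,y')\mid y'\text{ is not a cut point of }y\},\qquad \cF\coloneqq\{(y,y')\mid [y,y']\subset Y\},
\]
where $[y,y']$ is the straight segment. Then $\cF\subset\cU$ by Lemma \ref{geo}, and $\cF$ is the diagonal if $Y$ contains no segments. For $(y,y')\in\cU$, let $\Theta$ be the Jacobian of $\exp_y$ at $\exp_y^{-1}y'$. Let $\varkappa(\sigma)\ge0$ be the curvature, as a curve in $\RR^n$, of the minimizing geodesic from $y$ to $y'$ at the fraction $\sigma\in[0,1]$ of its length. The special function of this paper is
\begin{equation}\label{special}
\mathcal E(\mu;y,y')\coloneqq\EE\exp\Big(-e^{-i\pi/4}\mu\int_0^1\ex(\sigma)\varkappa(\sigma)\md\sigma\Big),
\end{equation}
where $\ex$ is the standard Brownian excursion on $[0,1]$.

Fix $\chi_0\in C_c^\infty(\cU)$ equal to $1$ near $\cF$, and $\chi\in C^\infty_c([0,\infty))$ equal to $1$ on $[0,\max d]$. To an amplitude $b(s,y,y')$ we associate the operators
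\begin{gather}
\cK(s)f(y)\coloneqq\int_Y\Phi\,\chi_0\,b\,f(y')\md y',\qquad \Phi\coloneqq(4\pi is)^{-m/2}e^{id^2/4s}\Theta^{-1/2},\label{Kdef}\\
\Lpar(\lambda)\coloneqq-\tfrac12\tr L+\frac{e^{-i\pi/4}}{\sqrt{4\pi}}\ \fp\int_0^\infty\chi(|\lambda|s)\,e^{i\lambda^2s}\,\cK(s)\,\frac{\mathrm ds}{s^{3/2}} .\label{par}
\end{gather}
Here $\fp\int_0^\infty Fs^{-3/2}\md s=\lim_{\eta\to0}\big(\int_\eta^\infty Fs^{-3/2}\md s-2\eta^{-1/2}F(0)\big)$ when $F(s)=F(0)+O(s)$.

\begin{theo}\label{t1}
There is an amplitude $b\sim\sum_{j\ge0}b_j$, with $b_0=\mathcal E(d^2/\sqrt{2s};y,y')$ and $b_j=O(s^{j/2})$ given by the explicit recursion of \S\ref{s2}, for which the following hold.
\begin{enumerate}
\item[(i)] For $\lambda\in\cQ$ the kernel of $\Lambda(\lambda)-\Lpar(\lambda)$ lies in $C^\infty(Y\times Y)$, and each of its derivatives is $O(|\lambda|^{-\infty})$.
\item[(ii)] For real $\lambda\ge1$ the kernel of $\Lambda(\lambda)$ is $O(\lambda^{-\infty})$ on compact sets disjoint from $\cF$. Uniformly on compact subsets of $\cU$, and for $\lambda d\ge1$, it equals
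\begin{equation}\label{kernel}
\Big(\frac{\lambda}{2\pi i d}\Big)^{m/2}\frac{e^{i\lambda d}}{d\,\Theta^{1/2}}\left[\mathcal E\big(\sqrt{\lambda d^3};y,y'\big)+O\Big(\frac1{\lambda d}+\sqrt{\frac d\lambda}\,\Big)\right].
\end{equation}
\end{enumerate}
\end{theo}

A more precise version is Theorem \ref{main}. Extend $\Lpar$ to $\re\lambda<0$ by the symmetry above, and let $\mathcal Pg$ be the right side of \eqref{kirch} with $\Lpar$ in place of $\Lambda$.

\begin{theo}\label{t2}
The operator $\mathcal P$ is a parametrix for \eqref{wave}: the map $g\mapsto u-\mathcal Pg$ has a kernel in $C^\infty(\RR\times\overline\Omega\times\RR\times Y)$.

Let $g^\eps=G(t,y,\phi(t,y)/\eps)$, where $G$ is smooth with compact $t$-support, $\phi$ is smooth and real, and $\partial_t\phi\ne0$ on the $(t,y)$-support of $G$. Let $u^\eps$ be the corresponding solution of \eqref{wave}. Then, in $C^\infty(\RR\times\overline\Omega)$:
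\begin{enumerate}
\item[(i)] \emph{(Wavetrains)} If $G(t,y,\theta)$ is periodic in $\theta$ with mean zero, then $u^\eps-\mathcal Pg^\eps=O(\eps^\infty)$.
\item[(ii)] \emph{(Pulses)} If $G$ and its derivatives decay rapidly in $\theta$, then $u^\eps-\mathcal Pg^\eps\sim\sum_{j\ge1}\eps^jr_j$, with $r_j$ smooth and independent of $\eps$. All $r_j$ vanish if the Fourier transform of $G$ in $\theta$ vanishes near $0$.
\end{enumerate}
\end{theo}

For plane waves the parametrix can be evaluated further. Let $|\omega|=1$, and let $u_\lambda$ be the sum of $e^{i\lambda\omega\cdot x}$ and an outgoing wave, with $u_\lambda|_Y=0$. Put
\[
\cJ_\lambda(y)\coloneqq e^{-i\lambda\omega\cdot y}\,\partial_\nu u_\lambda(y),\qquad y\in Y.
\]
Suppose $\omega$ is tangent to $Y$ at $y_0$, and let $\Gamma$ be the geodesic of $Y$ with $\Gamma(0)=y_0$ and $\dot\Gamma(0)=\omega$. The ray $y_0+x\omega$ grazes to order $k$, meaning that its distance to $Y$ vanishes to exact order $2k$, precisely when
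\begin{equation}\label{order}
\langle L\dot\Gamma(x),\dot\Gamma(x)\rangle=a\,x^{2k-2}+O(x^{2k-1})\quad\text{for some }a>0.
\end{equation}
This follows by integrating $\ddot\Gamma=-\langle L\dot\Gamma,\dot\Gamma\rangle\nu$ twice.

\begin{theo}\label{t3}
\emph{(i)} Uniformly on $Y$, $\cJ_\lambda=2i\lambda\min(\omega\cdot\nu,0)+O(\lambda^{2/3})$.

\emph{(ii)} Assume \eqref{order} and put $\delta=(a^2\lambda)^{-1/(4k-1)}$. Locally uniformly in $\xi\in\RR$,
\begin{equation}\label{fock}
\cJ_\lambda(\Gamma(\delta\xi))\sim a^{\frac1{4k-1}}\lambda^{\frac{2k}{4k-1}}\Big(\Psi_k(\xi)+\sum_{j\ge1}\delta^j\Psi_{k,j}(\xi)\Big),
\end{equation}
with smooth coefficients. The leading one depends only on $k$:
\[
\Psi_k(\xi)=\frac{i\xi^{2k-1}}{2k-1}-\frac{e^{-i\pi/4}}{\sqrt{2\pi}}\ \fp\int_0^\infty e^{iS_k(\xi,\tau)}\,\EE\,e^{-e^{-i\pi/4}Z_k(\xi,\tau)}\frac{\mathrm d\tau}{\tau^{3/2}},
\]
where
\[
S_k=\frac{\xi^{4k-1}-(\xi-\tau)^{4k-1}}{2(2k-1)^2(4k-1)},\qquad Z_k=\tau^{3/2}\int_0^1\ex(\sigma)(\xi-\sigma\tau)^{2k-2}\md\sigma .
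\]
\end{theo}

\begin{rem}
(i) The function $\Psi_k$ is smooth and $\min(\xi^{2k-1},0)$ is not. Hence on the scale $\delta$ about a grazing point of order $k$, the error in Theorem \ref{t3}(i) has exact size $\lambda^{2k/(4k-1)}$. In particular the exponent $2/3$ is sharp.

(ii) We use neither the grazing set assumption nor the reflected flow map assumption of \cite{WW25,WW26b}. The former can fail for convex obstacles \cite{WW26a}.

(iii) Unlike those papers, we do not treat nonlinear equations or variable coefficients.
\end{rem}

\subsection{Background}
Parametrices for first order grazing are due to Melrose \cite{Mel75} and Taylor \cite{Tay76}, and are built from Airy functions. For obstacles of positive curvature, Theorem \ref{t3} (with $k=1$) is contained in the corrected Kirchhoff approximation of Melrose and Taylor \cite{MT85}, which justifies the formulas of Fock \cite{Foc65}. Semilinear diffraction at first order grazing points is studied in \cite{Che96,MSZ96}.

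At higher order, Melrose and Sj\"ostrand \cite{MS78} determined the propagation of singularities by energy methods, which give no formula for the solution. The results of \cite{WW25,WW26b} give the leading term in $H^1$. In that norm the transition region described by \eqref{fock} is invisible. For the related problem of a point of inflection, see \cite{Smy85}.

We borrow three ideas. Complex scaling up to the boundary of a strictly convex obstacle was developed by Harg\'e and Lebeau \cite{HL94} and by Sj\"ostrand and Zworski \cite{SZ95}. The use of Wiener integrals in diffraction was proposed by Buslaev \cite{Bus68}. For heat kernels outside strictly convex bodies it was carried out by Ikeda and Kusuoka \cite{IK88} and by Hsu \cite{Hsu89}, and functionals of the same kind as \eqref{special} appear in this approach. Finally, our transport equations are modeled on the Hadamard construction of the heat kernel. What is new is an expansion to all orders at real frequencies, with estimates that need no lower bound on the curvature.

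\subsection{Brownian excursions versus Airy functions}
Let $r$ be the distance to $Y$. After the rotation $r=e^{i\pi/4}\rho$, the Helmholtz operator generates a diffusion in $\rho$ coupled to a Schr\"odinger flow on $Y$. We freeze the path of the diffusion. What remains is a Schr\"odinger equation on $Y$ with a time-dependent complex metric, and we solve it by transport along geodesics. By convexity, the main effect of the path is to damp the amplitude at a rate proportional to the curvature $\kappa$ of the geodesic.

The higher transport equations contain large terms. All of them are controlled by the damping, because of two inequalities that hold on every convex obstacle:
\[
|LV|^2\lesssim\langle LV,V\rangle,\qquad|\nabla\kappa|^2\lesssim\kappa .
\]
This is why the order of grazing plays no role. Averaging over the paths that return to the boundary then produces \eqref{special}.

When $\varkappa$ is constant the Airy function reappears. If $-a_j$ are its zeros, the Darling--Louchard formula (see \cite{Jan07}) states that
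\[
\EE\exp\Big(-\mu\int_0^1\ex\Big)=\sqrt{2\pi}\,\mu\sum_j\exp\big(-2^{-1/3}a_j\mu^{2/3}\big).
\]
The leading term of \eqref{kernel} is then a sum of the creeping waves $\exp\big(i\lambda d+ie^{i\pi/3}a_j(\lambda\varkappa^2/2)^{1/3}d\big)$ of \cite{LK59}.

\subsection{Organization of the paper}
In \S\ref{s2} we define the amplitudes and state the main result, Theorem \ref{main}. The amplitudes are estimated in \S\ref{s3}. In \S\ref{s4} we continue outgoing solutions to complex $r$. Theorem \ref{main} is proved in \S\ref{s5}, Theorems \ref{t1} and \ref{t2} in \S\ref{s6}, and Theorem \ref{t3} in \S\ref{s7}. Appendix \ref{app} contains two standard tools.

\begin{nota}
\begin{enumerate}
\item We write $\zeta\coloneqq e^{i\pi/4}$, and $i^{-m/2}$ means $\bar\zeta^{\,m}$. The product $\langle\cdot,\cdot\rangle$ is complex bilinear, and $\langle r\rangle=(1+|r|^2)^{1/2}$.
\item The letter $C$ denotes a constant, possibly an exponent. It may depend on the obstacle and on the number of derivatives taken, but never on $s$, $\lambda$ or the path.
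\item The variable $s$ ranges over $(0,s_0]$, where $\supp\chi\subset[0,s_0)$.
\item We realize $\ex$ as $|\mathbf b|$, where $\mathbf b$ is the standard Brownian bridge from $0$ to $0$ in $\RR^3$; see \cite[Ch.~XII]{RY99}.
\end{enumerate}
\end{nota}

\section{Amplitudes and main result}\label{s2}

\subsection{Boundary geodesics}
For $(y,v)\in TY$ let $\gamma(\sigma)=\exp_y(\sigma v)$ and
\[
\kappa_\sigma(y,v)\coloneqq\langle L\dot\gamma(\sigma),\dot\gamma(\sigma)\rangle\ge0 .
\]
Then $\ddot\gamma=-\kappa_\sigma\nu$ and $\kappa_{\sigma'}(y,\sigma v)=\sigma^2\kappa_{\sigma\sigma'}(y,v)$. Writing $y'=\exp_yv$, we identify $\cU$ with an open subset of $TY$ whose fibers are star-shaped. On $\cU$ we have $d=|v|$, $\kappa_\sigma=d^2\varkappa(\sigma)$ and $\mathrm dy'=\Theta\md v$. The vector field $V\coloneqq v\cdot\partial_v$ equals $\nabla_{y'}(d^2/2)=\dot\gamma(1)$, and $\dive V=m+V\log\Theta$.

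\begin{lem}\label{geo}
The set $\cF$ is a compact subset of $\cU$. A point of $\cU$ lies in $\cF$ if and only if $\kappa_\sigma=0$ for all $\sigma\in[0,1]$. At such a point the Hessian of $d^2/2$ in $y'$ is the identity.
\end{lem}

\begin{proof}
Clearly $\cF$ is closed. A segment contained in $Y$ is the unique minimizing geodesic between its endpoints. Along it $\kappa_\sigma=0$, so $L\dot\gamma=0$ because $L\ge0$. By the Gauss equation the Jacobi operator along $\gamma$ vanishes. Hence there are no conjugate points, and the Hessian is the Euclidean one. Conversely, if $\kappa_\sigma\equiv0$ then $\ddot\gamma=0$.
\end{proof}

\subsection{Transport equations}
By convexity, $(r,y)\mapsto y+r\nu(y)$ is a diffeomorphism from $[0,\infty)\times Y$ onto $\overline\Omega$. With $J=\det(1+rL)$ and $\mathsf G=(1+rL)^{-2}$ we have
\begin{equation}\label{lap}
J^{1/2}\Delta J^{-1/2}=\partial_r^2+A(r),\qquad A(r)\coloneqq\dive(\mathsf G\nabla\,\cdot\,)+q(r,y).
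\end{equation}
Here $\dive$ and $\nabla$ refer to $Y$, and $q=-J^{-1/2}\big(\partial_r^2+\dive\mathsf G\nabla\big)J^{1/2}$. Since $L\ge0$, the coefficients are holomorphic near $\re r\ge0$, and there all their derivatives are $O(\langle r\rangle^C)$. The operator $A(r)$ is its own transpose.

Let $A(r)$ act in the variable $y'$. For $\psi=d^2/4s$ we have $\nabla\psi=V/2s$, and so
\[
e^{-i\psi}(\partial_s-iA)e^{i\psi}=\partial_s-iA+\frac1s\langle\mathsf GV,\nabla\rangle+\frac{\dive(\mathsf GV)}{2s}+\frac{i\langle(\mathsf G-1)V,V\rangle}{4s^2}.
\]
Conjugating also by $s^{-m/2}\Theta^{-1/2}$ gives
\begin{equation}\label{conj}
\Phi^{-1}(\partial_s-iA(r))\Phi=\partial_s+\frac1sV-\frac{ir}{2s^2}\langle LV,V\rangle-\cR(s,r),
\end{equation}
where
\begin{equation}\label{Rdef}
\begin{split}
\cR\coloneqq\Theta^{1/2}\Big(iA&-\frac1s\langle(\mathsf G-1)V,\nabla\rangle-\frac1{2s}\dive\big((\mathsf G-1)V\big)\Big)\Theta^{-1/2}\\
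&-\frac i{4s^2}\langle(\mathsf G-1+2rL)V,V\rangle .
\end{split}
\end{equation}

A \emph{path} is a continuous function $\beta\ge0$ on $[0,s_0]$ with $\beta(s)=O(s^{1/3})$. We put $r=\zeta\beta(s)$ in \eqref{conj} and define
\begin{equation}\label{Zdef}
Z(s,y,v)\coloneqq\frac1{2s}\int_0^1\beta(\sigma s)\kappa_\sigma(y,v)\md\sigma\ \ge0,\qquad
\widetilde\cR\coloneqq e^{\bar\zeta Z}\,\cR(s,\zeta\beta(s))\,e^{-\bar\zeta Z}.
\end{equation}
Then $(\partial_s+s^{-1}V)Z=\beta(s)\langle LV,V\rangle/2s^2$. Since $-i\zeta=\bar\zeta$, it follows that
\[
\big(\partial_s-iA(\zeta\beta(s))\big)\,\Phi e^{-\bar\zeta Z}c=\Phi e^{-\bar\zeta Z}\big(\partial_s+s^{-1}V-\widetilde\cR\big)c .
\]
We solve the transport equations $(\partial_s+s^{-1}V)c_{j+1}=\widetilde\cR c_j$ by setting
\begin{equation}\label{rec}
c_0\coloneqq1,\qquad c_{j+1}(s,y,v)\coloneqq s\int_0^1(\widetilde\cR c_j)(\sigma s,y,\sigma v)\md\sigma .
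\end{equation}
We show in \S\ref{s3} that these integrals converge with all their derivatives in $(y,v)$. Thus $c_j$ is smooth in $(y,v)$ and $C^1$ in $s>0$, and at time $s$ it depends only on $\beta|_{[0,s]}$. The sum telescopes:
\begin{equation}\label{tele}
\big(\partial_s-iA(\zeta\beta(s))\big)\,\Phi e^{-\bar\zeta Z}\sum_{j\le N}c_j=-\Phi e^{-\bar\zeta Z}\widetilde\cR c_N .
\end{equation}

The amplitudes are the averages over excursions of duration $s$:
\begin{equation}\label{bdef}
b_j(s,y,y')\coloneqq\EE\big[e^{-\bar\zeta Z}c_j\big]\quad\text{with}\quad\beta(\sigma s)=\sqrt{2s}\,\ex(\sigma),\ \ 0\le\sigma\le1 .
\end{equation}
For this path $Z=(2s)^{-1/2}\int_0^1\ex(\sigma)\kappa_\sigma\md\sigma$, so $b_0$ is as in Theorem \ref{t1}. Let $\cK_N$ and $\Lambda_N$ denote the operators \eqref{Kdef} and \eqref{par} with $b=\sum_{j\le N}b_j$.

\begin{theo}\label{main}
Let $\cO$ be any bounded convex open set with $C^\infty$ boundary.
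\begin{enumerate}
\item[(i)] On compact subsets of $\cU$,
\begin{equation}\label{symb}
|(s\partial_s)^l\partial_{y,y'}^\alpha b_j|\le C\,s^{j/2-|\alpha|/4}\,\big(\EE\,e^{-Z}\big)^{1/2}.
\end{equation}
The last factor is at most $1$, and it is $O(s^\infty)$ on compact subsets of $\cU\setminus\cF$.
\item[(ii)] There is $l_0$ such that $\|\cK_N(s)f-f\|_{L^\infty}\le Cs\|f\|_{C^{l_0}}$ for $N\ge m+2$. In particular $\Lambda_N$ is well defined.
\item[(iii)] For every $M$, and all sufficiently large $N$,
\[
\|\Lambda(\lambda)f-\Lambda_N(\lambda)f\|_{C^M(Y)}\le C|\lambda|^{-M}\|f\|_{H^{-M}(Y)},\qquad\lambda\in\cQ,\ f\in C^\infty(Y).
\]
\end{enumerate}
\end{theo}

\section{The size of the amplitudes}\label{s3}

The estimates of this section are deterministic. Given $s$, we rescale the path by writing
\[
\beta(\sigma s)=s^{1/2}X(\sigma),\quad0\le\sigma\le1,\qquad\|X\|\coloneqq1+\sup_\sigma\sigma^{-1/3}X(\sigma).
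\]
Then $Z$ and $c_j$ are functions of $(s,y,y',X)$. In this section $\partial_s$ is taken with $X$ fixed.

\begin{prop}\label{size}
On compact subsets of $\cU$ the following hold.
\begin{enumerate}
\item[(i)] $|(s\partial_s)^l\partial^\alpha_{y,y'}(e^{-\bar\zeta Z}c_j)|\le C\|X\|^Cs^{j/2-|\alpha|/4}e^{-Z/2}$.
\item[(ii)] $|\partial^\alpha_{y,y'}(e^{-\bar\zeta Z}\widetilde\cR c_j)|\le C\|X\|^Cs^{j/2-1-|\alpha|/4}$.
\item[(iii)] For some integer $P=P(j)$, $s^Pc_j$ is a smooth function of $(s^{1/2},y,y')$ up to $s=0$, and each of its derivatives is $O(\|X\|^C)$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{1. The recursion along a ray.} Use a local trivialization of $TY$, and let $(y,v)$ range over a compact subset of $\cU$ with star-shaped fibers. Put
\[
C_j(\sigma)\coloneqq c_j(\sigma s,y,\sigma v),\qquad Z_\sigma\coloneqq Z(\sigma s,y,\sigma v)=\frac1{2\sqrt s}\int_0^\sigma X(\sigma')\kappa_{\sigma'}(y,v)\md\sigma'.
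\]
Let $\ell_i$ be the components of $L\dot\gamma(\sigma)$ in normal coordinates at $y$. We have the identities
\[
\mathsf G-1=-r(2+rL)\mathsf G\,L,\qquad\mathsf G-1+2rL=r^2L(3+2rL)\mathsf G\,L .
\]
At the point $(\sigma s,y,\sigma v)$ we have $V=\sigma\dot\gamma(\sigma)$ and $r=\zeta s^{1/2}X(\sigma)$, and differentiation in the normal coordinates is $\sigma^{-1}\partial_v$. So \eqref{Rdef} takes the form
\begin{equation}\label{sR}
s\cR=s\sum_{|\alpha|\le2}p_\alpha(\sigma^{-1}\partial_v)^\alpha+\frac{s^{1/2}X}\sigma\Big(p+\sum p_{ii'}\ell_i\partial_{v_{i'}}\Big)+X^2\sum p'_{ii'}\ell_i\ell_{i'} ,
\end{equation}
with $X=X(\sigma)$. Each coefficient denoted by $p$ is a smooth function of $(\zeta hX(\sigma),y,\sigma v)$, where $h=s^{1/2}$, and its derivatives grow polynomially in the first argument. The recursion \eqref{rec} reads
\begin{equation}\label{rec2}
C_{j+1}(\sigma)=\int_0^\sigma\big(e^{\bar\zeta Z_{\sigma'}}\,s\cR\,e^{-\bar\zeta Z_{\sigma'}}C_j\big)(\sigma')\md\sigma'.
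\end{equation}
Until step \textbf{5} we treat the $h$ in the coefficients as an independent parameter in $[0,s_0^{1/2}]$.

\textbf{2. A symbol class.} Put $\varpi\coloneqq s^{1/4}\sigma^{-2/3}$. Then
\begin{equation}\label{varpi}
\sigma\lesssim\varpi^{-1}\le s^{-1/4},\qquad s^{-1/2}\int_0^\sigma X\le\|X\|\varpi^{-2}.
\end{equation}
For a weight $W\ge0$, write $c\in S(W)$ if all derivatives satisfy
\[
|(s\partial_s)^l\partial_h^{l'}\partial_y^{\alpha'}\partial_v^\alpha c|\le C(\|X\|+Z_\sigma)^C\,W\,s^{-|\alpha'|/4}\varpi^{-|\alpha|}.
\]
By the Leibniz rule $S(W)S(W')\subset S(WW')$. We claim that
\begin{equation}\label{claims}
p\in S(1),\qquad Z_\sigma\in S(1),\qquad\ell_i\in S(\mu),\quad\text{where }\mu\coloneqq\kappa_\sigma^{1/2}+\varpi .
\end{equation}

The first claim holds because each $\partial_v$ falling on $p$ produces a factor $\sigma$.

For the second, note that $\kappa_\sigma$ is smooth and nonnegative on $TY$, so $|\partial_{y,v}\kappa_\sigma|\lesssim\kappa_\sigma^{1/2}$. By Cauchy--Schwarz and \eqref{varpi},
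\[
|\partial_{y,v}Z_\sigma|\lesssim Z_\sigma^{1/2}\|X\|^{1/2}\varpi^{-1}.
\]
Since $\kappa_\sigma(y,v)=\sigma^{-2}\kappa_1(y,\sigma v)$, we also have $\partial_y^{\alpha'}\partial_v^\alpha\kappa_\sigma=O(\sigma^{(|\alpha|-2)_+})$. So for $|\alpha|+|\alpha'|\ge2$,
\[
|\partial_y^{\alpha'}\partial_v^\alpha Z_\sigma|\lesssim\|X\|\varpi^{-2}\sigma^{(|\alpha|-2)_+}\lesssim\|X\|s^{-|\alpha'|/4}\varpi^{-|\alpha|}.
\]
Finally $s\partial_sZ_\sigma=-Z_\sigma/2$.

For the third claim, $L\ge0$ gives $|\ell_i|^2\lesssim\kappa_\sigma$. The function $\ell_i$ is $\sigma^{-1}$ times a smooth function of $(y,\sigma v)$ that vanishes at $v=0$. Its derivatives with $|\alpha|\ge1$ are therefore $O(\sigma^{|\alpha|-1})=O(\varpi^{1-|\alpha|})$. Its derivatives in $y$ alone are $O(1)=O(\varpi s^{-1/4})$. This proves \eqref{claims}.

\textbf{3. The operator is controlled by the damping.} By \eqref{claims}, the operator $e^{\bar\zeta Z_\sigma}\partial_ve^{-\bar\zeta Z_\sigma}$ maps $S(W)$ to $S(W/\varpi)$. Since $\sigma\varpi\lesssim1$, formula \eqref{sR} shows that $e^{\bar\zeta Z_\sigma}s\cR e^{-\bar\zeta Z_\sigma}$ maps $S(W)$ to $S(WW_1)$, where
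\[
W_1=\frac s{(\sigma\varpi)^2}+\frac{s^{1/2}X}\sigma+\frac{s^{1/2}X\mu}{\sigma\varpi}+X^2\mu^2 .
\]
The third term is bounded by the sum of the first and the fourth. The first two terms and $X^2\varpi^2$ are $O(\|X\|^2s^{1/2}\sigma^{-2/3})$. The remaining part of the fourth term is $X^2\kappa_\sigma=2s^{1/2}X\,\partial_\sigma Z_\sigma$. Hence
\begin{equation}\label{W1}
W_1\lesssim\|X\|^2s^{1/2}\sigma^{1/3}\big(\sigma^{-1}+\partial_\sigma Z_\sigma\big).
\end{equation}

\textbf{4. Induction.} We claim that $C_j\in S(s^{j/2}\sigma^{j/3})$. This is clear for $j=0$. The functions $Z_\sigma$ and $\varpi^{-1}$ are nondecreasing in $\sigma$, and
\[
\int_0^\sigma\sigma'^{(j+1)/3}\big(\sigma'^{-1}+\partial_{\sigma'}Z_{\sigma'}\big)\md\sigma'\lesssim\sigma^{(j+1)/3}(1+Z_\sigma).
\]
So \eqref{rec2} and \eqref{W1} give the claim for $j+1$. They also show that the integral converges absolutely with all its derivatives.

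\textbf{5. Conclusion.} Take $\sigma=1$ and $h=s^{1/2}$. Then $\varpi=s^{1/4}$, and the total derivative $s\partial_s$ is $s\partial_s+\frac12h\partial_h$. Powers of $Z$ are absorbed by $|e^{-\bar\zeta Z}|=e^{-Z/\sqrt2}$. This gives (i). Part (ii) follows in the same way, because $W_1\lesssim\|X\|^3$ at $\sigma=1$.

For (iii), keep $h$ independent. By \eqref{sR} and \eqref{rec2}, $C_j$ is a Laurent polynomial in $s^{1/2}$ whose degree is bounded in terms of $j$. Its coefficients are linear combinations of its values at finitely many fixed $s$. By step \textbf{4} they are smooth in $(h,y,v)$, with derivatives $O(\|X\|^C)$. Now put $h=s^{1/2}$.
\end{proof}

\section{Outgoing waves at complex distance from the boundary}\label{s4}

We use one a priori bound for the exterior Dirichlet Laplacian $\Delta_D$. For $\tilde\chi\in C^\infty_c(\RR^n)$, the outgoing resolvent satisfies
\begin{equation}\label{res}
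\|\tilde\chi(-\Delta_D-\lambda^2)^{-1}\tilde\chi\|_{L^2\to L^2}\le C,\qquad\lambda\in\cQ .
\end{equation}
For $\im\lambda=1$ this follows from the spectral theorem. For real $\lambda$ it is a weak form of the classical estimate for nontrapping obstacles \cite{ML68,Vai75,MS78}; see \cite[\S1.2]{BSW16}.

Extending $f$ into $\Omega$ and using \eqref{res} with elliptic regularity, we get $\|\Lambda f\|_{H^M}\le C|\lambda|^C\|f\|_{H^{M+2}}$ for $M\ge0$. By Green's identity $\Lambda$ is its own transpose. Therefore
\begin{equation}\label{neg}
\|\Lambda f\|_{H^{-M-2}}\le C|\lambda|^C\|f\|_{H^{-M}}.
\end{equation}

\begin{prop}\label{cont}
Let $\lambda\in\cQ$ and $f\in C^\infty(Y)$. There is $w\in C^2([0,\infty);C^\infty(Y))$, smooth for $\rho>0$, such that $w$, $w'$, $w''$ grow polynomially in each $C^l(Y)$, and
\begin{equation}\label{weq}
w''+iA(\zeta\rho)w+i\lambda^2w=0,\qquad w(0)=f,\qquad w'(0)=\zeta\big(\Lambda(\lambda)f+\tfrac12(\tr L)f\big).
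\end{equation}
Moreover, for every $M$ there is $M'$ such that for all $j\ge0$
\begin{equation}\label{wneg}
\|(\rho\partial_\rho)^jw(\rho)\|_{H^{-M'}}\le C_j|\lambda|^{M'}\langle\rho\rangle^{M'}\|f\|_{H^{-M}}.
\end{equation}
\end{prop}

\begin{proof}
\textbf{1. Continuation.} Let $u\in C^\infty(\overline\Omega)$ be the outgoing solution with boundary value $f$, and put $U(r,y)=J^{1/2}u(y+r\nu(y))$. By Green's formula,
\[
u(x)=\int_Y\big(\partial_{\nu(y')}E_\lambda(x-y')f-E_\lambda(x-y')\Lambda f\big)\md y',\qquad
E_\lambda=\frac i4\Big(\frac\lambda{2\pi R}\Big)^{\frac n2-1}H^{(1)}_{\frac n2-1}(\lambda R),
\]
where $R=|x-y'|$. For $x=y+r\nu(y)$ we have
\[
R^2=|y-y'|^2+2r\langle y-y',\nu(y)\rangle+r^2,
\]
and $\langle y-y',\nu(y)\rangle\ge0$ by convexity. If $\theta=\arg r$ and $|\theta|<\pi/2$, then $\arg R^2$ lies between $0$ and $2\theta$, and $|R^2|\ge|r|^2\cos\theta$. So $U$ extends holomorphically to $|\arg r|<\pi/2$, with values in $C^\infty(Y)$. By \eqref{lap} and analytic continuation,
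\begin{equation}\label{Ueq}
\partial_r^2U=-(A(r)+\lambda^2)U .
\end{equation}

For $0\le\theta\le\pi/3$ we have $0\le\arg(\lambda R)\le5\pi/6$. In this sector $H^{(1)}_\mu(z)$ and its derivatives are $O(1+|z|^{-C})$. Together with \eqref{neg} this gives, for all $j$, $l$ and $M$,
\begin{equation}\label{crude}
\|\partial_r^jU(r)\|_{C^l}\le C|\lambda|^C\big(|r|^{-1}+|r|\big)^C\|f\|_{H^{-M}},\qquad0\le\arg r\le\pi/3 .
\end{equation}
We put $w(\rho)\coloneqq U(\zeta\rho)$. It satisfies the differential equation in \eqref{weq} for $\rho>0$ and grows polynomially.

\textbf{2. Boundary values.} Fix $\lambda$, $f$ and $l$. Let $T_N$ be the Taylor polynomial of degree $N-1$ of $U$ at $r=0$, computed along the positive real axis. For $|r|\le1$, the norm $\|U-T_N\|_{C^l}$ is $O(r^N)$ on the real axis. By \eqref{crude} it is $O(|r|^{-p})$ for $0\le\arg r\le\pi/3$, with $p$ independent of $N$.

The logarithm of this norm is subharmonic, and $(\arg r)\log|r|$ is harmonic. The Phragm\'en--Lindel\"of principle in the variable $\log r$ therefore gives
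\[
\|(U-T_N)(\zeta\rho)\|_{C^l}=O\big(\rho^{(N-3p)/4}\big).
\]
Taking $N$ large, we obtain $w(\rho)=f+\zeta\rho\,\partial_rU(0)+O(\rho^2)$ in every $C^l$. Here $\partial_rU(0)=\Lambda f+\frac12(\tr L)f$. The equation now shows that $w$ is $C^2$ up to $\rho=0$.

\textbf{3. Proof of \eqref{wneg}.} Let $0\le\arg r\le\pi/3$. For $|r|\ge1$ we use \eqref{crude}. Suppose that for $|r|\le1$ and some integer $p\ge1$,
\[
\|U(r)\|_{H^{-l}}\le C|\lambda|^C|r|^{-p}\|f\|_{H^{-M}}.
\]
Integrate \eqref{Ueq} twice along the ray, starting from $|r|=1$, where \eqref{crude} bounds the initial values. This yields the same estimate with $(l,p)$ replaced by $(l+2,p-1)$. By \eqref{crude} the estimate holds for $l=0$ and some $p$. After $p$ steps we find
\[
\|U(r)\|_{H^{-M'}}\le C|\lambda|^{M'}\langle r\rangle^{M'}\|f\|_{H^{-M}}
\]
throughout the sector, for some $M'$. Cauchy's inequalities on the discs $|r-\zeta\rho|\le\rho/10$ give \eqref{wneg}.
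\end{proof}

\section{Proof of the main theorem}\label{s5}

The plan is to pair the exact solution $w$ of Proposition \ref{cont} with the approximate kernel \eqref{tele} along a Brownian path. This gives an exact formula for $\Lambda-\Lambda_N$.

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{1. Proof of (i).} Apply Proposition \ref{size}(i) with $X=\sqrt2\,\ex$. Cauchy--Schwarz and Lemma \ref{bm}(i) give \eqref{symb}.

Consider a compact subset of $\cU\setminus\cF$. By Lemma \ref{geo} there are $c>0$ and finitely many intervals $I\subset[0,1]$ such that, at each point of this set, $\kappa_\sigma\ge2c$ on one of them. So on this set, for any path,
\begin{equation}\label{damp}
e^{-Z}\le\sum_I\exp\Big(-cs^{-1/2}\int_IX\Big).
\end{equation}
By Lemma \ref{bm}(ii), the expectation of the right side is $O(s^\infty)$.

\textbf{2. The equation along a Brownian path.} Let $B$ be Brownian motion in $\RR^3_z$ with generator $\Delta_z$ and $B(0)=0$, and take $\beta=|B|$. Conditioned on $B(s)=s^{1/2}x$, the rescaled path $X$ has the law described in Lemma \ref{bm}.

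We use two probability measures: the law of $B$, and the law of $B$ conditioned to vanish at some time $s_1\ge s$. Under both, $x$ is a centered Gaussian vector with bounded covariance, so Lemma \ref{bm} applies uniformly. We write $\|\cdot\|_p$, $p<\infty$, for the $L^p$ norm with respect to either measure.

Fix $N\ge m+2$ and put
\[
K\coloneqq\Phi\chi_0e^{-\bar\zeta Z}\sum_{j\le N}c_j,\qquad F\coloneqq\big(\partial_s-iA(\zeta\beta(s))\big)K .
\]
Let $K_s$ and $F_s$ be the operators with these kernels. Since $A$ is its own transpose,
\begin{equation}\label{path}
\partial_sK_s\varphi=K_s\big(iA(\zeta\beta(s))\varphi\big)+F_s\varphi,\qquad\varphi\in C^\infty(Y).
\end{equation}
By \eqref{tele},
\[
F=-\chi_0\Phi e^{-\bar\zeta Z}\widetilde\cR c_N-i[A,\chi_0]\,\Phi e^{-\bar\zeta Z}\sum_{j\le N}c_j .
\]
We bound the first term by Proposition \ref{size}(ii); each derivative of $\Phi$ costs at most $s^{-1}$. The second term is supported in a compact subset of $\cU\setminus\cF$, so we can use Proposition \ref{size}(i) and \eqref{damp}. This gives
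\begin{equation}\label{Fest}
\big\|\,\|F(s)\|_{C^l(Y\times Y)}\big\|_p\le Cs^{(N-m)/2-1-l}.
\end{equation}

\textbf{3. Small times, and proof of (ii).} At $v=0$ we have $Z=0$ and $\Theta=\chi_0=1$. Stationary phase in $v$ (Lemma \ref{sp}) and Proposition \ref{size}(i) give, for some fixed $l$,
\[
|K_s\varphi(y)-\varphi(y)|\le C\|X\|^Cs^{1/2}\|\varphi\|_{C^l}.
\]
So $K_s\varphi(y)\to\varphi(y)$ in $L^p$ as $s\to0$. Moreover, by \eqref{Fest} the right side of \eqref{path} is $O(\|\varphi\|_{C^{l+2}})$ in $L^p$. Integrating \eqref{path} from $0$, we obtain
\begin{equation}\label{small}
\|K_s\varphi(y)-\varphi(y)\|_p\le Cs\|\varphi\|_{C^{l+2}}.
\end{equation}
By \eqref{bdef} we have $\cK_N(s)=\EE[K_s\mid B(s)=0]$. Hence \eqref{small}, for the conditioned measure, proves (ii).

\textbf{4. It\^o's formula.} From now on $\EE$ refers to the unconditioned law. Let $w$ be given by Proposition \ref{cont}, and put $\varphi(z)\coloneqq w(|z|)/|z|$. By \eqref{weq}, as distributions on $\RR^3$ with values in $C^\infty(Y)$,
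\[
\big(\Delta_z+iA(\zeta|z|)+i\lambda^2\big)\varphi=-4\pi f\,\delta_0 .
\]
Let $\varphi_\eps=\delta_\eps*\varphi$, where $\delta_\eps\in C_c^\infty(\RR^3)$ is an approximate identity. The process $K_s$ is adapted and $C^1$ in $s>0$, and its kernel has moments of all orders. It\^o's formula and \eqref{path} give
\[
\frac{\mathrm d}{\mathrm ds}\Big(e^{i\lambda^2s}\,\EE K_s\varphi_\eps(B(s))\Big)
=e^{i\lambda^2s}\,\EE\Big[K_s\big(\Delta_z+iA+i\lambda^2\big)\varphi_\eps(B(s))+F_s\varphi_\eps(B(s))\Big].
\]

Let $\eps\to0$. The functions $\varphi$ and $w''(|z|)/|z|$ are locally square integrable and grow polynomially. So, locally uniformly in $s>0$, we have $\varphi_\eps(B(s))\to\varphi(B(s))$ and
\[
\big(\Delta_z+iA+i\lambda^2\big)\varphi_\eps(B(s))+4\pi f\,\delta_\eps(B(s))\to0
\]
in mean square, with values in $C(Y)$. The conditional expectation $\EE[K_sf\mid B(s)=z]$ is continuous in $z$. This follows by dominated convergence in \eqref{rec2}, using the bounds of \S\ref{s3}. The density of $B(s)$ at $0$ is $(4\pi s)^{-3/2}$. Therefore the function
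\[
I(s)\coloneqq\EE\big[\beta(s)^{-1}K_sw(\beta(s))\big]
\]
satisfies
\begin{equation}\label{ito}
\frac{\mathrm d}{\mathrm ds}\big(e^{i\lambda^2s}I(s)\big)=e^{i\lambda^2s}\Big(\EE\big[\beta(s)^{-1}F_sw(\beta(s))\big]-\frac{\cK_N(s)f}{\sqrt{4\pi}\,s^{3/2}}\Big).
\end{equation}

\textbf{5. An exact formula for the error.} We have $\EE\beta(s)^{-1}=(\pi s)^{-1/2}$ and $\|\beta(s)^{-1}\|_2\lesssim s^{-1/2}$. Insert $w(\rho)=f+\rho w'(0)+O(\rho^2\langle\rho\rangle^C)$ in the definition of $I$ and use \eqref{small}. For fixed $\lambda$ and $f$ this gives
\[
I(\eta)=(\pi\eta)^{-1/2}f+w'(0)+O(\eta^{1/2}),\qquad\eta\to0 .
\]
Multiply \eqref{ito} by $\chi(|\lambda|s)$, integrate over $[\eta,\infty)$, and let $\eta\to0$. The singular term $(\pi\eta)^{-1/2}f=(4\pi)^{-1/2}\,2\eta^{-1/2}f$ is exactly the one subtracted in the finite part. With the value of $w'(0)$ from \eqref{weq}, we obtain
\[
(\Lambda-\Lambda_N)f=-\bar\zeta\,(R_1+R_2),
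\]
where
\begin{align*}
R_1&\coloneqq\int_0^\infty\chi(|\lambda|s)e^{i\lambda^2s}\,\EE\big[\beta(s)^{-1}F_sw(\beta(s))\big]\md s,\\
R_2&\coloneqq\int_0^\infty|\lambda|\chi'(|\lambda|s)e^{i\lambda^2s}I(s)\md s .
\end{align*}

\textbf{6. Estimate of $R_1$.} Fix $M$ and take $M'$ from \eqref{wneg}. For $\lambda\in\cQ$ we have $|e^{i\lambda^2s}|\le1$. By \eqref{Fest}, \eqref{wneg} and H\"older's inequality,
\[
\|R_1\|_{C^M}\le C|\lambda|^{M'}\|f\|_{H^{-M}}\int_0^{s_0/|\lambda|}s^{(N-m-3)/2-M-M'}\md s .
\]
Since $M'$ does not depend on $N$, this is at most $C|\lambda|^{-M}\|f\|_{H^{-M}}$ for $N$ large.

\textbf{7. Estimate of $R_2$.} By Brownian scaling, the law of the rescaled path $X$ does not depend on $s$. Hence
\[
e^{i\lambda^2s}I(s)=\EE\int_Ye^{i(\lambda^2s+d^2/4s)}\,\frac{\mathsf a(s,y,y',X)}{X(1)}\,w\big(s^{1/2}X(1),y'\big)\md y',
\]
where $\mathsf a=(4\pi is)^{-m/2}s^{-1/2}\Theta^{-1/2}\chi_0e^{-\bar\zeta Z}\sum_{j\le N}c_j$.

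On the support of $\chi'(|\lambda|s)$ we have $s\sim|\lambda|^{-1}$ and $|\lambda|s\ge d$, so
\[
|\lambda^2-d^2/4s^2|\ge\tfrac34|\lambda|^2.
\]
Integrate by parts $l$ times in $s$, with $X$ fixed. Each integration gains a factor $(|\lambda|^2s)^{-1}\sim|\lambda|^{-1}$. Indeed $s\partial_s$ costs nothing when it falls on $\mathsf a$, by Proposition \ref{size}(i), or when it falls on $w$, by \eqref{wneg}. We must then take $M$ derivatives in $y$, and $M'$ derivatives in $y'$ in order to pair with $H^{-M'}$. Each of these costs at most $|\lambda|$. Therefore
\[
\|R_2\|_{C^M}\le C_l\,|\lambda|^{(m+1)/2+M+2M'-l}\,\|f\|_{H^{-M}}.
\]
Taking $l$ large completes the proof of (iii).
\end{proof}

\section{Diffraction of pulses and wavetrains}\label{s6}

\begin{proof}[Proof of Theorem \ref{t1}]
\textbf{1. Summation.} By \eqref{symb} and Borel's lemma, there is an amplitude $b$ such that for every $N$ the difference $b-\sum_{j\le N}b_j$ satisfies the bounds \eqref{symb} of $b_{N+1}$. Theorem \ref{main}(ii) then holds for $\cK$ as well. For large $N$ the kernel of $\Lpar-\Lambda_N$ is bounded in $C^M$ by
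\[
C\int_0^{s_0/|\lambda|}s^{(N-m)/2-1-M}\md s .
\]
Together with Theorem \ref{main}(iii) and the Sobolev embedding, this proves (i).

\textbf{2. The kernel.} We are free to choose $\chi_0$ equal to $0$ near a given compact set disjoint from $\cF$. This proves the first assertion of (ii).

For the second, choose $\chi_0=1$ on the given compact subset of $\cU$, and substitute $s=d\theta/2\lambda$. Off the diagonal, the kernel of $\Lpar$ is the oscillatory integral
\[
\frac{\bar\zeta\,\Theta^{-1/2}}{\sqrt{4\pi}\,(4\pi i)^{m/2}}\Big(\frac{2\lambda}d\Big)^{\frac{m+1}2}\int_0^\infty e^{\frac{i\lambda d}2(\theta+\theta^{-1})}\,\chi\Big(\frac{d\theta}2\Big)\,b\Big(\frac{d\theta}{2\lambda},y,y'\Big)\frac{\mathrm d\theta}{\theta^{(m+3)/2}}.
\]
By \eqref{symb}, all derivatives $(\theta\partial_\theta)^l$ of $\chi b$ are bounded. So a dyadic piece away from $\theta=1$ contributes $O\big((\lambda d\max(\theta,\theta^{-1}))^{-\infty}\big)$ to the integral. Stationary phase at $\theta=1$ shows that the integral equals
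\[
\zeta\Big(\frac{2\pi}{\lambda d}\Big)^{1/2}e^{i\lambda d}\Big(b\big(\tfrac d{2\lambda},y,y'\big)+O\big(\tfrac1{\lambda d}\big)\Big).
\]
Since $b=b_0+O(s^{1/2})$, this is \eqref{kernel}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $R(\lambda;y,y')$ be the kernel of $\Lambda-\Lpar$. By \eqref{kirch}, the map $g\mapsto u-\mathcal Pg$ has the kernel
\[
\mathsf K(t,x;t',y')=-\frac1{2\pi}\int_{\im\lambda=1}e^{-i\lambda(t-t')}\int_YE_\lambda(x-y)R(\lambda;y,y')\md y\md\lambda .
\]
On $\im\lambda=1$ the single layer potential maps $C^\infty(Y)$ to $C^\infty(\overline\Omega)$ with bounds polynomial in $|\lambda|$. This follows from its $H^1(\RR^n)$ bound and elliptic regularity for transmission problems \cite[Ch.~4]{McL00}. Since $R=O(|\lambda|^{-\infty})$ in $C^\infty$, the kernel $\mathsf K$ is smooth.

Now $u^\eps-\mathcal Pg^\eps=\iint\mathsf K\,G(t',y',\phi/\eps)\md t'\md y'$. After a partition of unity we may use $\phi$ as a coordinate in place of $t'$. In case (i), $G$ has periodic $\theta$-primitives of all orders, and repeated integration by parts gives $O(\eps^\infty)$. In case (ii), substitute $\phi=\eps\theta$ and expand in $\eps$. We find
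\[
r_{j+1}=\frac1{j!}\iint\theta^j\,\partial_\phi^j\Big(\frac{\mathsf K\,G(\cdot,\cdot,\theta)}{|\partial_t\phi|}\Big)\Big|_{\phi=0}\md\theta\md y'.
\]
These terms vanish when all moments of $G$ in $\theta$ vanish. Both arguments apply equally to the $(t,x)$-derivatives of $\mathsf K$.
\end{proof}

\section{The boundary flux near a grazing point}\label{s7}

\begin{proof}[Proof of Theorem \ref{t3}]
On $Y$ put $\phi(y)=\omega\cdot y$, $\vartheta=\omega\cdot\nu$ and $f=e^{i\lambda\phi}$. Then $|\nabla\phi|^2+\vartheta^2=1$ and $\cJ_\lambda=i\lambda\vartheta-e^{-i\lambda\phi}\Lambda f$. By Theorem \ref{t1}, with $s=t/\lambda$,
\begin{equation}\label{plane}
\Lambda f+\tfrac12(\tr L)f=\frac{\bar\zeta\lambda^{1/2}}{\sqrt{4\pi}}\ \fp\int_0^\infty\chi(t)e^{i\lambda t}\,\cK(t/\lambda)f\,\frac{\mathrm dt}{t^{3/2}}+O(\lambda^{-\infty}).
\end{equation}
Let $\chi_1$ be a smooth cutoff equal to $1$ near $t=0$ and supported in $t\le t_1$, where $t_1>0$ is small. We split $\chi=\chi_1+(\chi-\chi_1)$.

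\textbf{1. The part $\chi-\chi_1$.} This is $\lambda^{(m+1)/2}$ times an integral in $(t,y')$ with phase $\lambda\Xi$, where
\[
\Xi=t+\frac{d^2}{4t}+\phi(y').
\]
By \eqref{symb}, each derivative of the amplitude costs at most $\lambda^{1/4}$. We use a partition of unity. Patches that miss $\cF$ contribute $O(\lambda^{-\infty})$ by Theorem \ref{main}(i). So do patches without critical points of $\Xi$, by Lemma \ref{sp}.

At a critical point we have $d=2t$ and $\nabla\phi(y')=-V/2t$, which is a unit vector. So $\vartheta(y')=0$, and the Hessian $-\vartheta L$ of $\phi$ vanishes at $y'$. If also $(y,y')\in\cF$, then $y'=y-2t\omega$, and by Lemma \ref{geo} the Hessian of $\Xi$ in $y'$ is $(2t)^{-1}\mathrm{Id}$. Stationary phase in $y'$ bounds such a patch by $O(\lambda^{1/2})$.

Thus this part is $O(\lambda^{1/2})$ uniformly on $Y$. Under \eqref{order} no segment $[y_0-2t\omega,y_0]$ with $t>0$ lies in $Y$. In that case this part is $O(\lambda^{-\infty})$ for $y$ near $y_0$.

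\textbf{2. The part $\chi_1$.} The phase of $\cK(s)f$ is $s^{-1}\big(|v|^2/4+t\phi(\exp_yv)\big)$. For $t\le t_1$ it has a single critical point $v(t,y)=O(t)$, which is nondegenerate and smooth up to $t=0$. Put $y_t=\exp_yv(t,y)$. At the critical point $V=-2t\nabla\phi(y_t)$. The function
\[
\psi(t,y)\coloneqq t+\frac{|v(t,y)|^2}{4t}+\phi(y_t)-\phi(y)
\]
vanishes at $t=0$, and
\begin{equation}\label{psi}
\partial_t\psi=1-|\nabla\phi(y_t)|^2=\vartheta(y_t)^2 .
\end{equation}
By Lemma \ref{sp} and \eqref{symb} we have $e^{i\lambda(t-\phi)}\cK(s)f=e^{i\lambda\psi}\mathcal A$, where for every $N$
\begin{equation}\label{Aexp}
\mathcal A=\sum_{j+l\le N}s^l(\mathcal L_lb_j)\big|_{v=v(t,y)}+O(s^{(N+1)/2}).
\end{equation}
Here $\mathcal L_l$ is a differential operator in $v$ of order at most $2l$, with coefficients smooth in $(t,y)$, and $\mathcal L_0=\alpha(t,y)=1+O(t)$.

In particular $\mathcal A-\alpha b_0=O(s^{1/2})$. This difference is also $O(\lambda^Ct)$, by Theorem \ref{main}(ii) and the bound
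\[
|b_0-1|\le\EE Z\lesssim\lambda^{1/2}t^{3/2}.
\]
Using the second estimate for $t\le\lambda^{-2C-1}$ and the first elsewhere, we see that the contribution of $\chi_1$ to $e^{-i\lambda\phi}\Lambda f$ is
\begin{equation}\label{lead}
\frac{\bar\zeta\lambda^{1/2}}{\sqrt{4\pi}}\ \fp\int_0^\infty\chi_1(t)\,e^{i\lambda\psi}\,\alpha\,b_0\big(t/\lambda,y,y_t\big)\frac{\mathrm dt}{t^{3/2}}+O(\log\lambda).
\end{equation}

\textbf{3. Proof of (i).} Put $t_0=\lambda^{-1/3}$ and $\vartheta_0=\vartheta(y)$. In \eqref{lead} the range $t\ge t_0$ contributes $O(\lambda^{1/2}t_0^{-1/2})=O(\lambda^{2/3})$. On $t\le t_0$ we may replace $\alpha b_0$ by $1$, with an error $O(\lambda^{1/2}t_0^{1/2}+\lambda t_0)=O(\lambda^{2/3})$. By \eqref{psi}, $\partial_t\psi=(\vartheta_0+O(t))^2$. Fix a large constant $C_0$.

If $|\vartheta_0|\le C_0t_0$, then $\lambda\psi=O(t/t_0)$. So the remaining term is $O(\lambda^{2/3})$, and so is $\lambda\vartheta_0$.

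If $|\vartheta_0|\ge C_0t_0$, use $t'=\psi/\vartheta_0^2=t(1+O(t/|\vartheta_0|))$ as a new variable. This does not change the finite part, and
\[
t^{-3/2}\md t=t'^{-3/2}\big(1+O(t'/|\vartheta_0|)\big)\md t'.
\]
Dropping the $O$-term and extending the integral to infinity both cost $O(\lambda^{2/3})$. What remains is
\[
\frac{\bar\zeta\lambda^{1/2}}{\sqrt{4\pi}}\ \fp\int_0^\infty e^{i\lambda\vartheta_0^2t'}\frac{\mathrm dt'}{t'^{3/2}}=i\lambda|\vartheta_0| .
\]
In both cases $\cJ_\lambda=i\lambda(\vartheta-|\vartheta|)+O(\lambda^{2/3})$, which is (i).

\textbf{4. Geometry near $y_0$.} Assume \eqref{order}. Take $y=\Gamma(x)$ and put $\varepsilon=|x|+t$. Since $\ddot\Gamma=-\langle L\dot\Gamma,\dot\Gamma\rangle\nu$, we have $\dot\Gamma(x)-\omega=O(|x|^{2k-1})$. Hence $\nabla\phi(\Gamma(x))=\dot\Gamma(x)+O(|x|^{2k-1})$, and
\begin{equation}\label{theta}
\vartheta(\Gamma(x))=(\omega-\dot\Gamma(x))\cdot\nu(\Gamma(x))=\frac{a\,x^{2k-1}}{2k-1}+O(x^{2k}).
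\end{equation}

Write $v(t,y)=-2t\,\mathrm v$. The critical point equation says that the geodesic with initial velocity $\mathrm v$ has velocity $\nabla\phi$ at time $-2t$. The vector $\dot\Gamma(x)$ satisfies this equation up to $O(\varepsilon^{2k-1})$, and the linearization in $\mathrm v$ is $\mathrm{Id}+O(t)$. Therefore
\[
\mathrm v=\dot\Gamma(x)+O(\varepsilon^{2k-1}),\qquad y_t=\Gamma(x-2t)+O(\varepsilon^{2k}).
\]
With \eqref{order}, \eqref{psi} and \eqref{theta} this gives
\begin{equation}\label{taylor}
\begin{split}
\psi&=\frac{a^2}{(2k-1)^2}\int_0^t(x-2t')^{4k-2}\md t'+O(\varepsilon^{4k}),\\
(2t)^{-2}\kappa_\sigma(y,v(t,y))&=a(x-2\sigma t)^{2k-2}+O(\varepsilon^{2k-1}).
\end{split}
\end{equation}
Both left sides are smooth functions of $(t,x)$.

\textbf{5. Proof of (ii).} Substitute $x=\delta\xi$ and $2t=\delta\tau$, with $\xi$ bounded. Then
\[
\lambda=a^{-2}\delta^{1-4k},\qquad\sqrt{2s}=a\delta^{2k}\tau^{1/2},\qquad(\lambda/\delta)^{1/2}=a^{\frac1{4k-1}}\lambda^{\frac{2k}{4k-1}}.
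\]
By \eqref{taylor} and Taylor's formula, $\lambda\psi$ and $\tau^{-3/2}Z$ are smooth in $(\tau,\xi,\delta)$ up to $\delta=0$. At $\delta=0$ we have $\lambda\psi=S_k$ and $Z=Z_k$. On the support of $\chi_1$ their derivatives are bounded by powers of $\langle\tau\rangle\|X\|$. If $t_1$ is small and $\tau$ is large, \eqref{taylor} also gives
\[
Z\ge c\,\tau^{3/2}\int_{1/2}^1\ex(\sigma)\md\sigma .
\]
So by Lemma \ref{bm}, $\EE[\|X\|^Ce^{-Z/2}]$ decays rapidly in $\tau$, uniformly in $\delta$.

Take $N\ge1$ in \eqref{Aexp}. The remainder contributes $O(\lambda^{-N/2})$ to \eqref{plane}. By Proposition \ref{size}(iii), the finite sum in \eqref{Aexp} has the form $s^{-P}\EE[e^{-\bar\zeta Z}H]$, where $H$ is smooth in $(s^{1/2},t,y)$ with derivatives $O(\|X\|^C)$. After multiplication by $\chi_1e^{i\lambda\psi}$ it therefore equals
\[
\delta^{-4kP}\tau^{-P}\mathsf F(\tau^{1/2},\xi,\delta),
\]
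where $\mathsf F$ is smooth up to $\tau=0$ and $\delta=0$, and decays rapidly in $\tau$ with all its derivatives.

For each fixed $\delta>0$ this expression is $1+O(\tau)$ as $\tau\to0$, by Theorem \ref{main}(ii) and \eqref{Aexp}. Hence $\tau^{-P}\mathsf F$ is itself smooth in $(\tau^{1/2},\xi,\delta)$, with no term linear in $\tau^{1/2}$. Its finite part integral against $\tau^{-3/2}\md\tau$ is then smooth in $(\xi,\delta)$ up to $\delta=0$.

Since $N$ is arbitrary, this and step \textbf{1} show that $\cJ_\lambda(\Gamma(\delta\xi))$ has a complete expansion in integer powers of $\delta$, with coefficients smooth in $\xi$. It remains to identify the first term. The same substitution turns \eqref{lead} into
\[
\Big(\frac\lambda\delta\Big)^{1/2}\Big(\frac{\bar\zeta}{\sqrt{2\pi}}\ \fp\int_0^\infty e^{iS_k}\,\EE e^{-\bar\zeta Z_k}\frac{\mathrm d\tau}{\tau^{3/2}}+O(\delta)\Big)+O(\log\lambda).
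\]
By \eqref{theta}, $i\lambda\vartheta=(\lambda/\delta)^{1/2}\big(i\xi^{2k-1}/(2k-1)+O(\delta)\big)$. So the expansion begins with $(\lambda/\delta)^{1/2}\Psi_k(\xi)$, which proves \eqref{fock}.
\end{proof}

\appendix

\section{Two technical tools}\label{app}

\begin{lem}\label{bm}
For $x\in\RR^3$ let $X(\sigma)=|\sigma x+\sqrt2\,\mathbf b(\sigma)|$.
\begin{enumerate}
\item[(i)] $\EE\|X\|^p\le C_p\langle x\rangle^p$ for every $p<\infty$.
\item[(ii)] Let $I\subset[0,1]$ be an interval of positive length. For every $M$ we have $\EE\exp(-\mu\int_IX)\le C_{I,M}\,\mu^{-M}$, uniformly in $x$ and $\mu>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) holds because the $C^{1/3}$ norm of $\mathbf b$ has finite moments of all orders \cite[Ch.~I]{RY99}.

For (ii), divide $I$ into $M$ intervals $I_j$ and put $g_j=\int_{I_j}(\sigma x_1+\sqrt2\,\mathbf b_1(\sigma))\md\sigma$. Then $\int_IX\ge\sum|g_j|$. The vector $(g_1,\dots,g_M)$ is Gaussian, and its covariance is independent of $x$. It is nondegenerate because the covariance operator of $\mathbf b_1$ is the inverse of the Dirichlet operator $-\partial_\sigma^2$. So this vector has a density bounded independently of $x$, and the expectation is at most $C\int_{\RR^M}e^{-\mu\sum|g_j|}\md g=C(2/\mu)^M$.
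\end{proof}

\begin{lem}\label{sp}
Let $\psi$ be a real smooth function on an open subset of $\RR^m$, depending smoothly on parameters in a compact set. Let $\mathsf a$ be supported in a fixed compact set, with $|\partial^\alpha\mathsf a|\le C_\alpha s^{-|\alpha|/4}$.

If $\psi$ has no critical point on that set, then $\int e^{i\psi/s}\mathsf a\md v=O(s^\infty)$. If it has a single critical point $v_0$, which is nondegenerate, then
\[
s^{-m/2}e^{-i\psi(v_0)/s}\int e^{i\psi/s}\mathsf a\md v=\sum_{l\le N}s^l\mathcal L_l\mathsf a(v_0)+O(s^{(N+1)/2}).
\]
The $\mathcal L_l$ are the usual stationary phase operators, of order at most $2l$. The implied constants are linear in finitely many of the $C_\alpha$.
\end{lem}

\begin{proof}
Apply \cite[Theorems 7.7.1 and 7.7.5]{Hor90}. In the first case each integration by parts gains $s^{3/4}$. In the second, the term of index $l$ is $O(s^{l/2})$. The remainder after $l$ terms is $O(s^{l-m/2}\|\mathsf a\|_{C^{2l}})=O(s^{(l-m)/2})$, and we take $l=N+m+1$.
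\end{proof}

\end{document}
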